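\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title[Flat orbits and maximal symmetry rank]{Flat orbits and maximal symmetry rank in non-negative sectional and positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

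\begin{document}

\begin{abstract}
Let a torus act isometrically on an \(n\)-manifold of non-negative sectional and positive Ricci curvature.
We show that an orbit which is a component of the fixed point set of a circle has dimension at most \(n/3\). This bound is local and sharp.
With the same method we prove both parts of the Maximal Symmetry Rank Conjecture for such metrics, in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about a class of Riemannian manifolds is how large a torus can act on its members.
In positive curvature it was answered by Grove and Searle \cite{GS}.
Here we study it in non-negative curvature. All manifolds are connected.
An effective action of \(T^k\) on an \(n\)-manifold is called isotropy-maximal if some isotropy group has dimension \(n-k\).

The Maximal Symmetry Rank Conjecture of Galaz-Garc\'ia and Searle \cite{GGS}, as sharpened by Escher and Searle \cite{ES}, concerns effective isometric \(T^k\)-actions on closed simply connected \(n\)-manifolds of non-negative sectional curvature.
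It predicts that \(k\leq 2n/3\), and that for \(k=\lfloor 2n/3\rfloor\) the manifold is a linear torus quotient of a product of spheres.
By \cite{ES} the second part is equivalent to the action being isotropy-maximal.
We prove the conjecture when the Ricci curvature is positive.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:A}
Let \(T^k\) act effectively and isometrically on a closed \(n\)-manifold \(M\) with \(\sec\geq 0\) and \(\Ric>0\).
Then \(k\leq 2n/3\). If \(k=\lfloor 2n/3\rfloor\), the action is isotropy-maximal.
If in addition \(M\) is simply connected, it is equivariantly diffeomorphic to the quotient of a product of spheres by a free linear torus action.
\end{theorem}

Here \(T^k\) acts on the quotient through a linear action on the spheres.
In particular, the conjecture holds for Einstein metrics.

Our second result puts no restriction on the dimension of the torus, and it is local.

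\begin{theorem}[Theorem \ref{thm:orbit}]\label{thm:B}
Let a torus \(T\) act isometrically on an \(n\)-manifold with \(\sec\geq 0\), and let \(O\) be a totally geodesic orbit along which \(\Ric>0\).
Then \(\dim O\leq n/2\).
If \(O\) is a component of the fixed point set of a circle in \(T\), then \(\dim O\leq n/3\).
Both bounds are sharp.
\end{theorem}

In the second case every subtorus which acts almost freely has dimension at most \(n/3\).
For simply connected rationally elliptic manifolds this bound is due to Galaz-Garc\'ia, Kerin and Radeschi \cite{GKR}. So it is a prediction of the Bott conjecture.

The Maximal Symmetry Rank Conjecture was proved for \(n\leq 6\) in \cite{GGS} and for \(n\leq 9\) in \cite{ES}. Its first part is known for \(n\leq 12\) \cite{ES}.
In higher dimensions it has been established for isotropy-maximal and almost isotropy-maximal actions \cite{ES,DES} and for rationally elliptic manifolds \cite{GKR,ES}.
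These results grew out of Wiemeler's classification of non-negatively curved torus manifolds \cite{W}.
For recent work around the conjecture see \cite{Ba,DGG}.
Positive Ricci curvature by itself allows \(k=n-2\), by Corro and Galaz-Garc\'ia \cite{CGG}.

We stress that we do not prove the conjecture as originally stated, since we assume \(\Ric>0\).
By B\"ohm and Wilking \cite{BW} every manifold covered by the conjecture has a metric with \(\Ric>0\), but that metric need not have \(\sec\geq 0\).
Example~\ref{ex:ricci} shows that, in dimensions \(n\equiv 1\bmod 3\), removing the assumption would require a global argument.

The last step of the proof of Theorem~\ref{thm:A} uses an argument from \cite{W}.
There one passes to fixed point components of subtori whose orbit spaces have small dimension, and returns to \(M\) along submanifolds of codimension two with the help of Spindeler's decomposition \cite{Sp}.
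In \cite{W} these submanifolds are supplied by a fixed point. For us the main task is to find them.

To this end we study the second variation of the sectional curvature at a flat totally geodesic orbit.
We show that such an orbit always has an infinitesimal deformation through flats.
Dividing out this deformation lowers the complex dimension of the normal space by one, and costs at most one direction of the orbit. Induction gives Theorem~\ref{thm:B}.
The deformation is found by a version of Berger's argument \cite{Be} at a minimum of the length of a Killing field, and the division is modelled on O'Neill's formula \cite{ON}.
The Gauss equation of the orbits has been used for local bounds on the symmetry rank by Mouill\'e \cite{Mo}. Florit's work on non-positive extrinsic curvature \cite{Fl} led us to look at totally geodesic orbits of subalgebras.

Section~\ref{sec:pre} contains the results we quote and the second variation formula.
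Section~\ref{sec:alg} is linear algebra.
Theorem~\ref{thm:B} is proved in Section~\ref{sec:orbit}, and it is extended to arbitrary orbits of minimal dimension in Section~\ref{sec:min}.
We prove Theorem~\ref{thm:A} in Section~\ref{sec:main} and give examples in Section~\ref{sec:ex}.

\section{Preliminaries}\label{sec:pre}

We use the following two results.

\begin{theorem}[{\cite{Sp}, see \cite[Section 6]{W}}]\label{thm:sp}
Let a circle act isometrically on a closed manifold \(M\) with \(\sec\geq 0\), and let \(F\) be a fixed point component of codimension two.
Then there is a closed submanifold \(N\subset M\) such that \(M\) is diffeomorphic to the union \(D(F)\cup_E D(N)\) of the normal disc bundles along their common boundary \(E\).
\end{theorem}

\begin{theorem}[{\cite[Theorem A]{ES}, completed by \cite{W2}}]\label{thm:es}
A closed simply connected manifold with \(\sec\geq 0\) and an isometric isotropy-maximal torus action is equivariantly diffeomorphic to the quotient of a product of spheres by a free linear torus action.
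\end{theorem}

Now let a torus \(T\) act isometrically on a manifold \(M\) with \(\sec\geq 0\).
We identify its Lie algebra \(\ft\) with a space of Killing fields.
We write \(R(u,v,w,z)=\la R(u,v)w,z\ra\), with the sign for which \(R(u,v,v,u)\geq 0\).
For \(X,Y\in\ft\) put
\[
A_X=\nabla X,\qquad h_{XY}=\tfrac12\Hess\la X,Y\ra .
\]
Then \(A_X\) is skew-symmetric, \(\nabla_vA_X=R(v,X)\), and
\begin{equation}\label{eq:grad}
A_XY=A_YX=-\tfrac12\grad\la X,Y\ra .
\end{equation}
This vector field is \(T\)-invariant and normal to the orbits.
Hence, at a point where it vanishes, \(h_{XY}\) vanishes on the tangent space of the orbit.

Differentiating \(A_XY=A_YX\) and using the Bianchi identity gives
\begin{equation}\label{eq:comm}
R(X,Y)=[A_X,A_Y].
\end{equation}
Differentiating \(\la X,Y\ra\) twice gives
\[
2\la h_{XY}v,w\ra=R(v,X,w,Y)+R(v,Y,w,X)+\la A_Xv,A_Yw\ra+\la A_Xw,A_Yv\ra .
\]
The Bianchi identity also gives \(R(v,Y,w,X)-R(v,X,w,Y)=R(X,Y,w,v)\). Together with \eqref{eq:comm} we obtain
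\begin{equation}\label{eq:mixed}
R(v,Y,w,X)=\la h_{XY}v,w\ra-\la A_Xv,A_Yw\ra .
\end{equation}
In particular, the Jacobi operator \(R(\cdot,X)X\) equals \(-A_X^2-h_{XX}\). So
\begin{equation}\label{eq:jac}
\la h_{XX}v,v\ra\leq|A_Xv|^2 .
\end{equation}

\begin{lemma}\label{lem:var}
Let \(X,Y\in\ft\), and assume that \(A_XX\), \(A_XY\) and \(A_YY\) vanish at \(p\).
Then for all \(x,v,w\in T_pM\),
\begin{multline}\label{eq:real}
|h_{XY}x-A_Yv-A_Xw|^2-\la h_{XX}x-2A_Xv,\,h_{YY}x-2A_Yw\ra\\
\geq\la h_{YY}v,v\ra-2\la h_{XY}v,w\ra+\la h_{XX}w,w\ra .
\end{multline}
\end{lemma}
\begin{proof}
Extend \(v\) and \(w\) to parallel fields along the geodesic \(\exp_p(\epsilon x)\).
At time \(\epsilon\) the non-negative number \(R(X+\epsilon v,Y+\epsilon w,Y+\epsilon w,X+\epsilon v)\) equals
\[
R(X,Y,Y,X)+2\epsilon R(X,Y,Y,v)+2\epsilon R(Y,X,X,w)+\epsilon^2Q+O(\epsilon^3),
\]
where
\[
Q=R(v,Y,Y,v)+R(w,X,X,w)+2R(X,Y,w,v)+2R(v,Y,w,X).
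\]
By \eqref{eq:grad} we have \(A_XY=-\epsilon h_{XY}x+O(\epsilon^2)\), and likewise for \(A_XX\) and \(A_YY\).
So by \eqref{eq:comm} the first three terms add up, modulo \(O(\epsilon^3)\), to \(\epsilon^2\) times
\[
|h_{XY}x|^2-\la h_{XX}x,h_{YY}x\ra-2\la h_{XY}x,A_Yv+A_Xw\ra+2\la h_{YY}x,A_Xv\ra+2\la h_{XX}x,A_Yw\ra .
\]
By \eqref{eq:comm} and \eqref{eq:mixed},
\[
Q=|A_Yv+A_Xw|^2-4\la A_Xv,A_Yw\ra-\la h_{YY}v,v\ra+2\la h_{XY}v,w\ra-\la h_{XX}w,w\ra .
\]
The sum of the last two expressions is non-negative. This is \eqref{eq:real}.
\end{proof}

\section{Systems and their modes}\label{sec:alg}

In this section we study inequality \eqref{eq:real} for its own sake.
All vector spaces are finite-dimensional, and Hermitian products are linear in the first variable.

\begin{definition}
A \emph{system} \(S=(V,H,P,h)\) consists of a real vector space \(V\), a Hermitian vector space \(H\), a linear map \(X\mapsto P_X\) and a symmetric bilinear map \((X,Y)\mapsto h_{XY}\) from \(V\) to the Hermitian operators on \(H\).
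We require that
\[
\Phi_{XY}(x,v,w)=|c|^2-\re\la a,b\ra-\la h_{YY}v,v\ra+2\re\la h_{XY}v,w\ra-\la h_{XX}w,w\ra
\]
is non-negative for all \(X,Y\in V\) and \(x,v,w\in H\), where
\[
a=h_{XX}x-2P_Xv,\qquad b=h_{YY}x-2P_Yw,\qquad c=h_{XY}x-P_Yv-P_Xw .
\]
\end{definition}

Taking \(x=v=0\) shows that \(\rho_X=P_X^2-h_{XX}\) is positive semidefinite.
The \emph{rank} \(\rk S\) is the rank of the semidefinite quadratic form \(X\mapsto\tr\rho_X\).
It is the codimension of the subspace \(\{X\in V:\rho_X=0\}\).

\begin{theorem}\label{thm:rank}
Every system satisfies \(\rk S\leq\dim_\C H\).
\end{theorem}

We need three lemmas for the proof.
Extend \(P\) and \(h\) to \(\hat V=V\oplus\R\one\) by setting \(P_\one=\mathrm{id}\) and \(h_{\one Y}=P_Y\) for all \(Y\in\hat V\).
Note that \(\rho_{X+t\one}=\rho_X\).

\begin{lemma}\label{lem:shift}
\((\hat V,H,P,h)\) is a system.
\end{lemma}
\begin{proof}
Let \(X,Y\in\hat V\). We differentiate \(\Phi_{X+t\one,Y}(x,v+tx,w)\) at \(t=0\).
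The derivatives of \(a\), \(b\), \(c\) are \(-2v\), \(0\), \(-w\). So we get
\[
2\re\bigl(-\la c,w\ra+\la v,b\ra-\la h_{YY}v,x\ra+\la P_Yv,w\ra+\la h_{XY}x,w\ra-\la P_Xw,w\ra\bigr).
\]
After inserting \(b\) and \(c\) all terms cancel.
Hence \(\Phi_{X+t\one,Y}(x,v+tx,w)\) does not depend on \(t\).
The same holds with \((X,v)\) and \((Y,w)\) exchanged.
So every value of \(\Phi\) on \(\hat V\) is already a value on \(V\).
\end{proof}

For \(\lambda\in V^*\) we pull this system back by \(X\mapsto X-\lambda(X)\one\).
This gives a system \(S^\lambda\) on \(V\) with the same operators \(\rho_X\) as \(S\).

\begin{definition}
A \emph{mode} of \(S\) is a pair \((x,\lambda)\) with \(0\neq x\in H\) and \(\lambda\in V^*\) such that
\begin{equation}\label{eq:mode}
h_{YY}x=2\lambda(Y)P_Yx-\lambda(Y)^2x\qquad\text{for all }Y\in V.
\end{equation}
Its \emph{flux} is the linear form \(Y\mapsto\la P_Yx,x\ra-\lambda(Y)|x|^2\).
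\end{definition}

Equation \eqref{eq:mode} says that all the operators \(h_{XY}\) of \(S^\lambda\) kill \(x\).
For a flat totally geodesic orbit, a mode is a normal field which is a Jacobi field along every geodesic of the flat.

\begin{lemma}\label{lem:exist}
If \(H\neq 0\), then \(S\) has a mode.
\end{lemma}
\begin{proof}
We may assume \(V\neq0\). Let \(U\in V\).
For large \(t\) the operator \(h_{U+t\one,U+t\one}=(P_U+t)^2-\rho_U\) is positive definite.
It is not positive definite when \(-t\) is the smallest eigenvalue of \(P_U\).
So there is a largest \(t=\kappa(U)\) for which it is singular.
For \(X=U+\kappa(U)\one\), both \(h_{XX}\) and \(P_X\) are positive semidefinite, and \(K=\ker h_{XX}\) is non-zero.

The function \(\kappa\) is semialgebraic.
Hence there is an open ball in \(V\) on which \(\kappa\) is smooth and \(\dim K\) is constant.
Let \(\Gamma\subset\hat V\) be the graph of \(\kappa\) over this ball. The spaces \(K\) form a smooth bundle over \(\Gamma\).

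Let \(X\in\Gamma\), \(Y\in T_X\Gamma\) and \(x\in K\). Extend \(x\) to a section of this bundle and differentiate in the direction \(Y\). We get
\begin{equation}\label{eq:diff}
2h_{XY}x+h_{XX}x'=0 .
\end{equation}
So \(h_{XY}x\) is orthogonal to \(K\).
Since \(0\leq h_{XX}\leq P_X^2\), we have \(\ker P_X\subset K\).
Therefore \(h_{XY}x=P_Xw\) for some \(w\in H\).
Now
\[
0\leq\Phi_{XY}(x,0,w)=-\la h_{XX}w,w\ra ,
\]
and so \(w\in K\).
It follows that \(\la P_Xw,w\ra=\la h_{XY}x,w\ra=0\).
Since \(P_X\) is semidefinite, we conclude that \(h_{XY}x=P_Xw=0\).

By \eqref{eq:diff} we have \(x'\in K\). Hence \(K\) is constant along \(\Gamma\).
Fix \(0\neq x\in K\), and differentiate \(h_{XX}x=0\) twice along the part of \(\Gamma\) over a line in \(V\).
The acceleration of this curve is \(\kappa''\one\). So its velocity \(Y\) satisfies
\[
h_{YY}x=-\kappa''P_Xx .
\]
On the other hand,
\[
0\leq\Phi_{XY}(x,\epsilon v,0)=2\epsilon\re\la P_Xv,h_{YY}x\ra+O(\epsilon^2)
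\]
for all \(v\) and \(\epsilon\).
So \(h_{YY}x\) lies both in the image and in the kernel of \(P_X\), and it vanishes.
This holds for all \(Y\in T_X\Gamma\). Hence \((x,-d\kappa)\) is a mode.
\end{proof}

Next we divide out a mode \((x_0,\lambda)\) with \(|x_0|=1\).
Replace \(S\) by \(S^\lambda\), so that \(h_{XY}x_0=0\) for all \(X,Y\).
Let \(V'\subset V\) be the kernel of the flux and \(H'=x_0^\perp\).
Put \(e_X=P_Xx_0\). This vector lies in \(H'\) if \(X\in V'\).
For \(X,Y\in V'\) let \(P'_X\) be the compression of \(P_X\) to \(H'\), that is, its restriction followed by the orthogonal projection. Put
\[
h'_{XY}x=h_{XY}x-2\la x,e_X\ra e_Y-2\la x,e_Y\ra e_X\qquad(x\in H').
\]

\begin{lemma}\label{lem:red}
\(S'=(V',H',P',h')\) is a system, and \(\rk S\leq\rk S'+1\).
If the flux vanishes, then \(\rk S\leq\rk S'\).
\end{lemma}
\begin{proof}
Let \(X,Y\in V'\) and \(x,v,w\in H'\).
We write \(v_X=\la v,e_X\ra\), and similarly for \(v_Y\), \(w_X\), \(w_Y\).
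Put
\[
\tilde v=v+2\la x,e_X\ra x_0,\qquad \tilde w=w+2\la x,e_Y\ra x_0 .
\]
The vectors \(a,b,c\) of \(S\) at \((x,\tilde v,\tilde w)\) and the vectors \(a',b',c'\) of \(S'\) at \((x,v,w)\) are related by
\[
a=a'-2v_Xx_0,\qquad b=b'-2w_Yx_0,\qquad c=c'-(v_Y+w_X)x_0 .
\]
Therefore \(\Phi'_{XY}(x,v,w)-\Phi_{XY}(x,\tilde v,\tilde w)\) equals
\[
4|v_Y|^2+4|w_X|^2-4\re(v_X\overline{w_Y}+v_Y\overline{w_X})-|v_Y+w_X|^2+4\re(v_X\overline{w_Y}),
\]
which is \(3|v_Y-w_X|^2\). So \(S'\) is a system.

Moreover, \(\la\rho'_Xx,x\ra=\la\rho_Xx,x\ra+3|\la x,e_X\ra|^2\) for \(x\in H'\).
If \(\rho'_X=0\), then \(e_X=0\) and \(\rho_X\) vanishes on \(H'\). Also \(\rho_Xx_0=P_Xe_X=0\), and so \(\rho_X=0\).
Hence \(\rk S\leq\rk S'+\dim V/V'\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
If \(H=0\), the rank is zero.
The general case follows by induction on \(\dim H\) from Lemmas~\ref{lem:exist} and~\ref{lem:red}.
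\end{proof}

A \emph{real system} \((V,H,A,h)\) consists of a Euclidean space \(H\), skew-symmetric operators \(A_X\) and symmetric operators \(h_{XY}\), depending linearly and symmetrically bilinearly on \(X,Y\in V\), which satisfy \eqref{eq:real}.
Its rank is that of the form \(\tr(-A_X^2-h_{XX})\).

Suppose that \(H\) has an orthogonal complex structure \(i\) which commutes with all these operators.
Then \(P=-iA\) defines a system of the same rank, as one sees by replacing \(v,w\) by \(-iv,-iw\) in \eqref{eq:real}.
This applies in particular to the complexification \(H\otimes\C\), on which \eqref{eq:real} holds by adding real and imaginary parts.

\begin{proposition}\label{prop:real}
Let \(S=(V,H,A,h)\) be a real system.
Let \(H=W\oplus L\) be an orthogonal splitting with \(h_{XY}W=0\) and \(A_XW\subset L\) for all \(X,Y\in V\).
Then \(\rk S\leq\dim L\).
The inequality is strict if \(L\neq 0\) and the compression of some \(A_X\) to \(L\) is invertible.
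\end{proposition}
\begin{proof}
A unit vector \(x_0\in W\) gives a mode \((x_0,0)\) of the complexification, and its flux vanishes.
The system obtained from Lemma~\ref{lem:red} is the complexification of a real system on \(x_0^\perp\).
It satisfies our assumptions with \(W\cap x_0^\perp\) in place of \(W\), because \(e_X\) is orthogonal to \(W\).
So by induction we may assume \(W=0\). Then the first claim follows from Theorem~\ref{thm:rank}.

Now assume that \(L=H\neq 0\) and that some \(A_X\) is invertible.
Let \((x_0,\lambda)\) be a mode of the complexification with \(|x_0|=1\).
If \(\lambda=0\), then the real or the imaginary part of \(x_0\) is a mode with vanishing flux. The claim follows from Lemma~\ref{lem:red} and Theorem~\ref{thm:rank}.

So let \(\lambda\neq0\).
Then \(y=\overline{x_0}\) is not a multiple of \(x_0\).
Otherwise we could take \(x_0\) real, and the imaginary part of \eqref{eq:mode} would give \(A_Yx_0=0\) for all \(Y\).
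The pair \((y,-\lambda)\) is a mode whose flux is the negative of that of \((x_0,\lambda)\).

We pass to \(S^\lambda\). There \((y,\theta)\) is a mode with the same flux, where \(\theta=-2\lambda\).
Put \(g=\la y,x_0\ra\) and \(y'=y-gx_0\neq 0\).
Pairing the equation \eqref{eq:mode} for \(y\) with \(x_0\), and using \(\theta\neq0\), we find \(2\la y,e_Y\ra=\theta(Y)g\) for all \(Y\).
Hence for \(Y\in V'\),
\begin{gather*}
h'_{YY}y'=h_{YY}y-2\theta(Y)g\,e_Y=2\theta(Y)P'_Yy'-\theta(Y)^2y',\\
\la P'_Yy',y'\ra-\theta(Y)|y'|^2=\la P_Yy,y\ra-\theta(Y)|y|^2=0 .
\end{gather*}
So \(S'\) has a mode with vanishing flux.
By Lemma~\ref{lem:red} and Theorem~\ref{thm:rank} we get \(\rk S'\leq\dim H-2\) and \(\rk S\leq\dim H-1\).
\end{proof}

\section{Totally geodesic orbits}\label{sec:orbit}

In this section we prove the following.

\begin{theorem}\label{thm:orbit}
Let a torus \(T\) act isometrically on an \(n\)-manifold \(M\) with \(\sec\geq 0\), and let \(O\) be a totally geodesic orbit along which \(\Ric>0\).
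Then \(\dim O\leq n/2\).
If \(O\) is a component of the fixed point set of a circle in \(T\), then \(\dim O\leq n/3\).
\end{theorem}

For later use we prove a more general lemma.
Let \(p\in M\), and let \(T_0\) be a subtorus which fixes \(p\).
Let \(F\) be the component of \(M^{T_0}\) through \(p\). Its codimension is even, and we denote it by \(2c\).
Let \(V\subset\ft\) be a subspace such that the evaluation \(V\to T_pM\) is injective and \(A_XY=0\) at \(p\) for all \(X,Y\in V\).
Let \(H_0\) be the orthogonal complement of \(V(p)\) in \(T_pF\).

\begin{lemma}\label{lem:split}
The operators \(A_X\) and \(h_{XY}\), for \(X,Y\in V\), define a real system \(S_0\) on \(H_0\).
If \(\Ric>0\) at \(p\), then \(\dim V\leq\rk S_0+c\).
\end{lemma}
\begin{proof}
These operators vanish on \(V(p)\), so they preserve its orthogonal complement.
They commute with \(T_0\), so they preserve \(H_0\) and the normal space \(\nu\) of \(F\).
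By Lemma~\ref{lem:var} we get real systems \(S_0\) on \(H_0\) and \(S_1\) on \(\nu\).

If \(\nu\neq0\), choose a circle in \(T_0\) which fixes no non-zero vector of \(\nu\).
Give \(\nu\) the complex structure for which all weights of this circle are positive.
It commutes with every operator that commutes with the circle.
So \(\rk S_1\leq c\) by Theorem~\ref{thm:rank}.

Since \(-A_X^2-h_{XX}\) is the Jacobi operator of \(X\), the quadratic forms of \(S_0\) and \(S_1\) add up to \(\Ric(X,X)\).
This form is positive definite on \(V\). Hence \(\dim V\leq\rk S_0+\rk S_1\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orbit}]
Let \(p\in O\), and let \(V\) be a complement of the isotropy algebra at \(p\).
By \eqref{eq:grad}, \(A_XY\) is the second fundamental form of \(O\). So it vanishes.

With \(T_0\) trivial, Lemma~\ref{lem:split} and Proposition~\ref{prop:real} give \(\dim O\leq n-\dim O\).
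If \(O\) is a component of the fixed point set of a circle \(T_0\), then \(H_0=0\). So \(\dim O\leq c=(n-\dim O)/2\).
\end{proof}

\section{Orbits of minimal dimension}\label{sec:min}

Let \(T=T^k\) act effectively and isometrically on a closed \(n\)-manifold \(M\) with \(\sec\geq0\).
Let \(T_0\) be the identity component of an isotropy group of maximal dimension, and let \(F\) be a component of \(M^{T_0}\).
Then \(T/T_0\) acts almost freely on \(F\). We put
\[
s=\dim T_0,\qquad r=k-s,\qquad \mu=\dim F-r,\qquad 2c=\codim F .
\]
So \(r\) is the minimal dimension of an orbit, and \(\mu\) is the dimension of \(F/T\).
The aim of this section is the following estimate.

\begin{theorem}\label{thm:min}
Assume that \(\Ric>0\). Then \(r\leq c\) if \(\mu=0\), and \(r<c+\frac32\mu\) if \(\mu>0\).
\end{theorem}

We may assume \(r>0\).
Let \(\ft_1\) be a complement of the Lie algebra of \(T_0\) in \(\ft\).
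Its non-zero elements are tangent to \(F\) and vanish nowhere on \(F\).
For \(\xi\in\ft_1^*\) the function
\[
\Psi_\xi(q,Y)=\tfrac12|Y(q)|^2-\xi(Y)
\]
therefore has a minimum on \(F\times\ft_1\).
We call \((p,X)\) \emph{minimal} if it is a global minimum point of some \(\Psi_\xi\).
Then \(\xi=\pi(p,X)\), where \(\pi(p,X)=\la X(p),\cdot\ra\in\ft_1^*\). Thus \(\pi\) maps the set of minimal pairs onto \(\ft_1^*\).

Let \((p,X)\) be minimal. Then \(A_XX=0\) at \(p\).
We give \(\ft_1\) the inner product of \(\ft_1(p)\) and write \(T_pF=\ft_1(p)\oplus L\) orthogonally. So \(\dim L=\mu\).
Let \(E\subset L\) be the image and \(V\subset\ft_1\) the kernel of the map \(Y\mapsto A_XY\).
Let \(\sigma:T_pF\to\ft_1\) be the adjoint of this map, and let \(h\) be the restriction of \(h_{XX}\) to \(T_pF\).
By \eqref{eq:grad} the Hessian of \(\Psi_\xi\) at \((p,X)\) is
\begin{equation}\label{eq:hess}
\la hv,v\ra-4\la\sigma(v),Y\ra+|Y|^2\geq 0\qquad(v\in T_pF,\ Y\in\ft_1).
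\end{equation}
Taking \(Y=2\sigma(v)\) gives
\begin{equation}\label{eq:four}
\la hv,v\ra\geq4|\sigma(v)|^2 .
\end{equation}

\begin{lemma}\label{lem:half}
We have \(2\dim E\leq\mu\).
If equality holds, then the compression \(B\) of \(A_X\) to \(L\) is invertible.
\end{lemma}
\begin{proof}
Let \(Z=\{v\in L:Bv\in E\}\), so that \(\dim Z\geq\dim E\).
For \(v\in Z\) choose \(Y\in\ft_1\) with \(A_XY=-Bv\).
Then \(A_X(v+Y)=-\sigma(v)\).
Since \(h\) vanishes on \(\ft_1(p)\), inequality \eqref{eq:jac} applied to \(v+Y\) gives \(\la hv,v\ra\leq|\sigma(v)|^2\).
By \eqref{eq:four} we get \(\sigma(v)=0\).
So \(Z\) is contained in the orthogonal complement \(E^\perp\) of \(E\) in \(L\). This proves the inequality.

In the case of equality we have \(Z=E^\perp\). Then \(B\) induces a surjection \(L\to L/E\).
Since \(B\) is skew-symmetric, \(Z\) is the orthogonal complement of \(B(E^\perp)\). Hence \(B(E^\perp)=E\), and \(B\) is onto.
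\end{proof}

Next we show that Lemma~\ref{lem:split} applies to \(V\) for a suitable minimal pair.
We need a variant of the argument of Morse and Sard \cite{Mor,Sa}.

\begin{lemma}\label{lem:sard}
Let \(\pi\) be a smooth map from a manifold to \(\R^r\), \(r>0\), and let \(\mathcal A\) be a subset whose image is not a null set.
Let \(\varphi_1,\varphi_2,\dots\) be smooth functions, defined on open sets, which vanish on \(\mathcal A\).
Then there are a point \(a\in\mathcal A\) and a submanifold \(N\) through \(a\) such that \(\pi|_N\) is a submersion at \(a\), and each \(\varphi_i|_N\) which is defined at \(a\) vanishes there to infinite order.
\end{lemma}
\begin{proof}
Choose a submanifold \(N\) of minimal dimension such that \(\pi(\mathcal A\cap N)\) is not a null set. Cover it by countably many charts.
If \(\varphi_i|_N\) vanishes to finite order at a point of \(\mathcal A\cap N\), then one of its partial derivatives \(\psi\) (possibly of order zero) satisfies \(\psi=0\) and \(d\psi\neq0\) there.
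So these points lie in countably many hypersurfaces of \(N\). By the choice of \(N\) their image is a null set.
The critical values of \(\pi|_N\) also form a null set, by Sard's theorem.
Any of the remaining points of \(\mathcal A\cap N\) will do.
\end{proof}

\begin{lemma}\label{lem:generic}
There is a minimal pair \((p,X)\) such that \(A_YY'=0\) at \(p\) for all \(Y,Y'\in V\).
\end{lemma}
\begin{proof}
Put \(f(q,Y)=\frac12|Y(q)|^2\). In a chart of \(F\) we write \(f_q\), \(f_{qq}\), \(f_{qY}\) and so on for its partial derivatives.
Choose \(j\) such that the set \(\mathcal A\) of minimal pairs at which \(h\) has rank \(j\) has an image under \(\pi\) which is not a null set.
We apply Lemma~\ref{lem:sard} to the components of \(f_q\) and to the \((j+1)\)-minors of \(f_{qq}\), in finitely many charts covering \(F\).
We obtain a minimal pair \((p,X)\) and a submanifold \(N\subset F\times\ft_1\).
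Let \(K=\ker h\).

The symmetric operator which belongs to the form \eqref{eq:hess} is
\[
\mathcal H(v,Y)=\bigl(hv-2A_XY,\;Y-2\sigma(v)\bigr).
\]
Its two components are the differentials of \(f_q\) and of \(\pi\).
So \(\mathcal H\) maps the tangent space of \(N\) onto \(0\oplus\ft_1\).
Hence \(\ker\mathcal H\) is orthogonal to \(0\oplus\ft_1\), and therefore \(\ker\mathcal H\subset K\oplus0\).

Let \(Y\in V\). Then \(\mathcal H(0,Y)=(0,Y)\).
Choose a tangent vector of \(N\) which is also mapped to \((0,Y)\). It has the form \((v,Y)\) with \(v\in K\).
Let \((p(t),X(t))\) be a curve in \(N\) with this velocity at \(t=0\).

Since \(p\) is a minimum point of \(f(\cdot,X)\), the cubic form \(f_{qqq}\) vanishes on \(K\).
Along the curve the \((j+1)\)-minors of \(f_{qq}\) have derivative zero at \(t=0\).
In a basis which diagonalizes \(h\), this shows that the derivative of \(f_{qq}\) vanishes on \(K\times K\).
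Hence \(f_{qqY}(w,w';Y)=0\) for all \(w,w'\in K\).

For \(w\in K\) the second derivative of \(f_q(w)\) along the curve vanishes as well:
\[
f_{qqq}(v,v,w)+2f_{qqY}(v,w;Y)+f_{qYY}(w;Y,Y)+\la hp'',w\ra-2\la\sigma(w),X''\ra=0 .
\]
We have just seen that the first two terms are zero.
The last two are zero because \(w\in K\) and by \eqref{eq:four}.
The middle term is \(-2\la A_YY,w\ra\). So \(A_YY\) is orthogonal to \(K\).

On the other hand, \eqref{eq:comm} gives
\[
R(X,Y,Y,X)=|A_XY|^2-\la A_XX,A_YY\ra=0 .
\]
The Jacobi operator of \(Y\) is semidefinite, so \(R(X,Y)Y=0\).
By \eqref{eq:comm} this means \(A_XA_YY=0\).
Since \(h\geq0\), it follows from \eqref{eq:jac} that \(A_YY\in K\).
Therefore \(A_YY=0\), and the lemma follows by polarization.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:min}]
Choose \((p,X)\) as in Lemma~\ref{lem:generic}. Note that \(X\in V\).
Put \(e=\dim E\), so that \(\dim V=r-e\).
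Let \(W\) be the orthogonal complement of \(V(p)\) in \(\ft_1(p)\).
Then \(H_0=W\oplus L\).
By \eqref{eq:grad} and the remark after it, this splitting satisfies the assumptions of Proposition~\ref{prop:real}.
With Lemma~\ref{lem:split} we get
\[
r\leq e+\rk S_0+c,\qquad \rk S_0\leq\mu .
\]
By Lemma~\ref{lem:half} we have \(e\leq\mu/2\).
If \(e=\mu/2>0\), then the same lemma and Proposition~\ref{prop:real} give \(\rk S_0<\mu\).
This proves the theorem.
\end{proof}

\section{Actions of maximal rank}\label{sec:main}

We can now prove our main theorem.

\begin{theorem}\label{thm:main}
Let \(T^k\) act effectively and isometrically on a closed \(n\)-manifold \(M\) with \(\sec\geq 0\) and \(\Ric>0\).
Then \(k\leq 2n/3\). If \(k=\lfloor 2n/3\rfloor\), the action is isotropy-maximal.
If in addition \(M\) is simply connected, it is equivariantly diffeomorphic to the quotient of a product of spheres by a free linear torus action.
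\end{theorem}

Theorem~\ref{thm:min} will leave only the cases in which \(F/T\) has dimension at most three. For these we need two topological lemmas.

By Cheeger and Gromoll \cite{CG}, the fundamental group of a closed manifold \(N\) with \(\sec\geq0\) contains a subgroup \(\mathbb Z^\beta\) of finite index.
We write \(\beta=\beta(N)\).
This number does not change under finite coverings, and \(b_1(N)\leq\beta(N)\).
The proof of the first lemma follows that of \cite[Lemma 7.1]{W}.

\begin{lemma}\label{lem:pi}
In the situation of Theorem~\ref{thm:sp} we have \(\beta(F)\leq\beta(M)+1\).
\end{lemma}
\begin{proof}
The boundary \(E\) is a circle bundle over \(F\). So it is connected, and \(\pi_1(E)\to\pi_1(F)\) is onto.

If \(\codim N\geq2\), then \(\pi_1(E)\to\pi_1(N)\) is onto with cyclic kernel.
The image of this kernel in \(\pi_1(F)\) is a cyclic normal subgroup.
By van Kampen's theorem the quotient is \(\pi_1(M)\), and the claim follows.

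If \(\codim N=1\), then \(E\to N\) is a double covering.
So \(M\) has a double cover which is the union of two copies of \(D(F)\) along \(E\).
We apply the previous argument to this cover.
\end{proof}

\begin{lemma}\label{lem:small}
Let \(T^r\) act almost freely on a closed manifold \(F\) with \(\sec\geq0\).
If \(\mu=\dim F-r\) is \(1\), \(2\) or \(3\), then \(r-\beta(F)\leq2\mu-3\).
\end{lemma}
\begin{proof}
The action lifts to the orientation cover, so we may assume that \(F\) is orientable.
Then \(Q=F/T^r\) is a closed orientable orbifold of dimension \(\mu\).
Its rational cohomology is the equivariant cohomology of \(F\). So we have an exact sequence
\[
0\to H^1(Q;\Q)\to H^1(F;\Q)\to H^1(T^r;\Q)\to H^2(Q;\Q).
\]
Hence \(r-b_1(F)\leq b_2(Q)-b_1(Q)\).
By Poincar\'e duality the right-hand side is at most \(-1\), \(1\), \(0\) for \(\mu=1,2,3\), respectively.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
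We use the notation of Section~\ref{sec:min}.
Since \(n=r+\mu+2c\) and \(k=r+s\), we have
\begin{equation}\label{eq:count}
2n-3k=\bigl(2\mu-(r-c)\bigr)+3(c-s).
\end{equation}
The torus \(T_0\) acts faithfully on a normal space of \(F\), so \(c\geq s\).
By Theorem~\ref{thm:min} the first summand in \eqref{eq:count} is non-negative, and it is greater than \(\mu/2\) if \(\mu>0\).
In particular, \(k\leq 2n/3\).

Now let \(k=\lfloor2n/3\rfloor\), that is, \(2n-3k\leq2\).
Then \(c=s\) and \(\mu\leq3\).
So the weights \(\chi_1,\dots,\chi_s\) of \(T_0\) on a normal space of \(F\) are linearly independent.
Let \(F_i\supset F\) be the fixed point component of the identity component of \(T_0\cap\bigcap_{j>i}\ker\chi_j\).
We obtain closed totally geodesic submanifolds
\[
M=F_0\supset F_1\supset\dots\supset F_s=F .
\]
Each \(F_i\) is a fixed point component of codimension two of a circle acting on \(F_{i-1}\).
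By Myers' theorem \(\beta(M)=0\). So Lemma~\ref{lem:pi} gives \(\beta(F)\leq s=c\).

If \(\mu>0\), then Lemma~\ref{lem:small} gives \(r-c\leq2\mu-3\).
By \eqref{eq:count} this contradicts \(2n-3k\leq2\).
Therefore \(\mu=0\) and \(n-k=2c-s=s\). So the action is isotropy-maximal.
The last statement follows from Theorem~\ref{thm:es}.
\end{proof}

\section{Examples}\label{sec:ex}

We close with examples which show the limits of our results. All spheres carry round metrics.

\begin{example}
The product of the equators in \((S^2)^d\) is a totally geodesic orbit of \(T^d\) of dimension \(n/2\).
For the standard action of \(T^{2d}\) on \((S^3)^d\subset(\C^2)^d\), consider the circle which rotates the second coordinate of every factor.
Its fixed point set is an orbit of dimension \(d=n/3\).
So both bounds in Theorem~\ref{thm:B} are attained.
\end{example}

\begin{example}
Let \(T^{2d-1}\) act on \((S^3)^d\) by the Hopf action on one factor and by the standard \(T^2\)-action on each of the others.
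Then \(2n-3k=3\), and the action is not isotropy-maximal.
So the condition \(2n-3k\leq 2\) in Theorem~\ref{thm:A} cannot be weakened.
\end{example}

\begin{example}\label{ex:ricci}
Let \(T^2\) act freely on \(S^3\times S^1\) by \((a,b)\cdot(z,w,u)=(az,bw,abu)\).
Take the product with the standard action of \(T^{2j}\) on \((S^3)^j\).
Then \(n=3j+4\) and \(k=2j+2=\lfloor2n/3\rfloor\), but the action is not isotropy-maximal.
The metric has \(\sec\geq0\), and no non-zero element of \(\ft\) is a parallel vector field.
The Ricci tensor vanishes only in the direction of the circle factor, and at a generic point this direction is not tangent to the orbit.
So a proof of the conjecture without the assumption \(\Ric>0\) has to exclude this local geometry by using the fundamental group.
\end{example}

\end{document}
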